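\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\F}{\mathrm F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Data-Driven Confidence Regions of Singular Subspaces\\ under Unknown Heteroskedastic Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A low-rank $d_1\times d_2$ matrix is observed once, in independent noise whose entries have unknown and unequal distributions. We construct confidence regions with asymptotically exact coverage for its leading $r$ singular subspaces. First, we derive a representation formula for a debiased spectral projector, with coefficients that do not depend on the noise law. Second, we show that this projector reveals its own distance to the truth up to a Gaussian error. Third, we estimate the variance of that error and prove a non-asymptotic normal approximation for the studentized projection distance.

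When $d_1\asymp d_2$, it suffices that $\lambda_r^2$ exceed the operator norm of the matrix of noise variances by a fixed factor larger than one. This threshold cannot be lowered. For incoherent signals the rank may grow as $(d_1+d_2)^{1/3}$ up to logarithms, the condition number is arbitrary, and no gaps among the leading singular values are needed. The results cover counts, noise with $4+\eps$ moments, and missing data and networks with polylogarithmically many observations per row.
\end{abstract}

\section{Introduction}

Leading singular vectors are the usual summary of a noisy data matrix. They give the factors of a recommender system, the embedding of a network and the principal directions of a table of counts. One would like to know how far this summary is from the truth, and to compute the answer from the same matrix. The theorems of Davis and Kahan \cite{DK} and Wedin \cite{Wedin}, and their refinements for random noise \cite{CZ}, bound the error up to a constant factor. A calibrated confidence region needs much more. The mean of the squared error exceeds its standard deviation by a factor of order at least the square root of the dimension, and the centering must be found to that relative precision.

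For identically distributed noise there is a detailed theory. Benaych-Georges and Nadakuditi \cite{BGN} found the first-order limits of the singular value decomposition (SVD). Bao, Ding and Wang \cite{BDW} found its fluctuations at fixed rank, and showed that they depend on higher cumulants of the noise. For standard Gaussian noise, Xia \cite{Xia} proved a normal approximation of the projection distance when $r^3\ll d_1+d_2$ and $\lambda_r^2\gg r(d_1+d_2)$, and derived confidence regions from it. These regions involve the true singular values, and the justification of a data-driven version was left open there. Related limit theorems are known for covariance matrices \cite{KL,HHY} and for common subspaces \cite{Agt}.

In each of the applications above, however, the noise law changes from entry to entry. For such noise, inference on rows and linear forms of singular vectors has been developed when the signal-to-noise ratio (SNR) diverges \cite{ALP,CWC,YCF}. For the whole subspace, the closest result we know is that of Brahma, Agterberg and Chen \cite{BAC} on networks with $n$ vertices. They assume fixed rank and eigenvalues of the order of the degree, and their data-driven version needs degrees much larger than $\sqrt n$. At bounded SNR even first-order questions are delicate. The SVD has a bias that depends on the unknown variances \cite{LWW}. Bao, Cheong, Li and Qiu \cite{BCLQ} recently obtained consistent estimates of the signal strengths and of overlaps by random splitting, above twice the threshold for $\lambda_r^2$ used below.

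Our aim is a confidence region that uses no knowledge of the noise laws and remains valid down to the phase transition. We observe
\begin{equation}\label{eq:model}
Y=M+Z\in\RR^{d_1\times d_2},\qquad Z_{ij}\ \text{independent},\quad \EE Z_{ij}=0,\quad \EE Z_{ij}^2=\sigma_{ij}^2 .
\end{equation}
Write $N=d_1+d_2$ and $\Sigma=(\sigma_{ij}^2)$. The signal has compact SVD $M=\bar U\bar\Lambda\bar V^\T$ and singular values $\lambda_1\ge\lambda_2\ge\cdots$. Its rank need not be known. For a given $r$, let $U,\Lambda,V$ be the leading $r$ singular vectors and values. The loss of an estimator is the squared projection distance
\[
\dist^2[(\hat U,\hat V),(U,V)]=\|\hat U\hat U^\T-UU^\T\|_\F^2+\|\hat V\hat V^\T-VV^\T\|_\F^2 .
\]
We obtain the following results.
\begin{enumerate}
\item We define matrices $\tilde U,\tilde V$ from the null vectors of a weighted Bethe Hessian, and expand them in non-backtracking powers of the noise (Theorem~\ref{thm:rep}). Their column spaces are our estimator $(\hat U,\hat V)$.
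\item The statistic
\[
\hat B=4r-2\tr(\tilde U^\T\tilde U)^{-1}-2\tr(\tilde V^\T\tilde V)^{-1}
\]
estimates the loss with an asymptotically centered normal error (Theorem~\ref{thm:clt}). The limiting variance depends on the noise only through $\Sigma$.
\item With an explicit statistic $\hat s$, the ratio $(\dist^2-\hat B)/\hat s$ is close to $\mathcal N(0,1)$ in Kolmogorov distance, uniformly over the model (Theorem~\ref{thm:stud}). This is our main result.
\item The resulting confidence balls have asymptotically exact coverage (Theorem~\ref{thm:cr}). When $d_1\asymp d_2$ and $M$ has rank $r$, the only condition on the singular values is $\lambda_r^2\ge(1+\delta)\|\Sigma\|$. For Gaussian noise with any product variance profile, no informative ball exists below this threshold (Theorem~\ref{thm:lower}).
\end{enumerate}
There are two costs relative to \cite{Xia}. Our regions are not centered at the SVD, and we need incoherent singular vectors. Some incoherence is unavoidable: a signal $\lambda e_1v^\T$ with Gaussian $v$ is the same as extra variance in the first row; see also \cite{ZCW}.

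Several ingredients come from earlier work. The Bethe Hessian was introduced as a spectral method by Saade, Krzakala and Zdeborov\'a \cite{SKZ14,SKZ15}, and tuning it to be singular appears in \cite{DCT}. Its link with non-backtracking walks is the weighted Ihara--Bass formula \cite{WF,BBK}. The first-order theory of non-backtracking outliers in sparse weighted models is due to \cite{SM,BCN}. The idea that left and right eigenvectors reveal overlaps with the truth, to first order, appears in \cite{BCN,BCLQ}. We use contour integrals as in \cite{KL,Xia} and count walks by the reduction used in \cite{FS,BBK}. What is new here is the second-order theory and the studentization.

Section~\ref{sec:rep} defines the estimator and gives the representation formula. Sections~\ref{sec:clt} and~\ref{sec:stud} state the normal approximations. Section~\ref{sec:cr} treats confidence regions, the sharpness of the threshold and examples. All proofs are in Section~\ref{sec:proofs}.

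\section{Representation formula of debiased spectral projectors}\label{sec:rep}

We write $\|\cdot\|$, $\|\cdot\|_\F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms. The largest row norm is $\|\cdot\|_{2,\infty}$, the largest absolute entry is $\|\cdot\|_{\max}$, and $W^{\circ j}$ is an entrywise power. Let $\dil(Y)=\left(\begin{smallmatrix}0&Y\\Y^\T&0\end{smallmatrix}\right)$ and set
\[
\hat A=\dil(Y),\quad A=\dil(M),\quad W=\dil(Z),\quad S=\dil(\Sigma),\quad L=\dil(\Lambda),\quad \Theta=\diag(U,V).
\]
Define $\bar L,\bar\Theta$ in the same way from $\bar\Lambda,\bar U,\bar V$. Then $\hat A=A+W$ and $A=\bar\Theta\bar L\bar\Theta^\T$. Rank and coherence enter through the single number
\[
\nu=N\|\bar\Theta\|_{2,\infty}^2 .
\]
It is of the order of the rank when $d_1\asymp d_2$ and the singular vectors are incoherent.

Fix $\delta\in(0,1)$. All constants $c,C,C_0$, and those implicit in $\asymp$, depend only on $\delta$. Our assumptions involve two unknown numbers $b\ge\sigma>0$.
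\begin{itemize}
\item[(A1)] $\delta\sigma^2\le\sigma_{ij}^2\le\sigma^2$ and $\EE|Z_{ij}|^p\le\frac12\,p!\,\sigma_{ij}^2b^{p-2}$ for all $i,j$ and all integers $p\ge2$.
\item[(A2)] $\lambda_r^2\ge(1+\delta)\max\{\|\Sigma\|,\ \lambda_{r+1}^2,\ \delta\sigma^2N\}$.
\item[(A3)] For a sufficiently large constant $C_0$,
\[
\eta:=\sqrt{\frac{\nu^3}{N}}+\frac{\nu b}{\sigma\sqrt N}\le(\log N)^{-C_0}.
\]
\end{itemize}
When $d_1\asymp d_2$ we have $\|\Sigma\|\asymp\sigma^2N$, so the last term in (A2) becomes inactive on decreasing $\delta$. There is no upper bound on $\lambda_1$. The singular values after $\lambda_r$ may lie above, at or below the threshold. The ratio $b/\sigma$ may be almost as large as $\sqrt N$, which allows very sparse data.

The estimator is built from $Y$ and $r$ in three steps.

\emph{Step 1.} Let $\tau$ be $(\log N)^3$ times the $\lceil\sqrt N\rceil$-th singular value of $Y$. Obtain $\hat W$ from $\hat A$ by setting to zero all eigenvalues of modulus larger than $\tau$. This removes only very strong components of the signal. Put $\hat S=\hat W^{\circ2}$.

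\emph{Step 2.} For $|w|>\|\hat W\|_{\max}$ define
\begin{equation}\label{eq:H}
H(w)=wI-\hat A+\Omega_{\hat W}(w),\qquad
\Omega_{\hat W}(w)=\diag\Big(\sum_j\frac{w\hat W_{ij}^2}{w^2-\hat W_{ij}^2}\Big)_{i}-\Big(\frac{\hat W_{ij}^3}{w^2-\hat W_{ij}^2}\Big)_{i,j}.
\end{equation}

\emph{Step 3.} Let $\tilde\lambda_1\ge\dots\ge\tilde\lambda_r$ be the $r$ largest real zeros of $\det H$, with multiplicity. Choose real null vectors $x_a$ of $H(\tilde\lambda_a)$ such that
\begin{equation}\label{eq:norm}
x_a^\T H'(\tilde\lambda_a)\,x_{a'}=\mathbb I(a=a')\qquad\text{whenever }\tilde\lambda_a=\tilde\lambda_{a'} .
\end{equation}
Split $\sqrt2\,x_a$ into $\tilde u_a\in\RR^{d_1}$ and $\tilde v_a\in\RR^{d_2}$, and collect these as the columns of $\tilde U$ and $\tilde V$. Let $\hat U,\hat V$ be orthonormal bases of the two column spaces. Put $\tilde\Theta=\diag(\tilde U,\tilde V)$ and $\tilde L=\dil(\diag(\tilde\lambda_1,\dots,\tilde\lambda_r))$.

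On the event that one of our statistics is not well defined, it may be given any value. We call $\tilde\Theta\tilde\Theta^\T$ the debiased spectral projector, although it is not idempotent.

A walk $\gamma=(i_0,\dots,i_k)$ on $\{1,\dots,N\}$ is \emph{non-backtracking} if no two consecutive edges $\{i_{j-1},i_j\}$ and $\{i_j,i_{j+1}\}$ coincide. Its weight is $W_\gamma=\prod_jW_{i_{j-1}i_j}$. Let $W^{(k)}_{ii'}$ be the total weight of such walks of length $k$ from $i$ to $i'$, with $W^{(0)}=I$. Put $k_*=\lceil4\log N/\log(1+\delta)\rceil$.

\begin{theorem}\label{thm:rep}
Assume (A1)--(A3). With probability at least $1-C\eta^{2/5}$, Steps 1--3 are well defined, $\tilde\Theta$ has full column rank, and there is an orthogonal matrix $O$ such that
\begin{gather}
\Big\|\tilde\Theta O^\T-\sum_{k=0}^{k_*}W^{(k)}\Theta L^{-k}\Big\|_\F\le\eta^{-1/4}\sigma\sqrt\nu\,\|\Lambda^{-1}\|_\F,\label{eq:rep1}\\
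\Big\|\Theta^\T\tilde\Theta\tilde\Theta^\T\Theta-I+\sum_{k=2}^{k_*}\sum_{j=1}^{k-1}L^{-j}\Theta^\T W^{(k)}\Theta L^{j-k}\Big\|_*\le\eta^{-1/2}\sigma^2\nu\,\|\Lambda^{-1}\|_\F^2.\label{eq:rep2}
\end{gather}
\end{theorem}

Formula \eqref{eq:rep2} explains the normalization \eqref{eq:norm}. The projection of $\tilde\Theta$ on the true subspace is almost orthonormal. Any excess of $\tilde\Theta^\T\tilde\Theta$ over the identity is therefore estimation error, and this excess is observed.

\begin{remark}
Suppose that all variances equal one, and replace $\Omega_{\hat W}(w)$ by its leading deterministic approximation $w^{-1}\diag(d_2I_{d_1},d_1I_{d_2})$. Then $H(w)$ is singular when $w^2+d_1+d_2+d_1d_2/w^2$ is a squared singular value of $Y$. Solving for $w$ gives the shrinkage estimator proposed in \cite{Xia}. The first term of $\Omega_{\hat W}$ adapts this correction to unequal variances, and the second removes the effect of skewness.
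\end{remark}

\section{Normal approximation of the projection distance}\label{sec:clt}

From now on $\dist^2$ stands for $\dist^2[(\hat U,\hat V),(U,V)]$. Define
\[
\hat K=(\tilde\Theta^\T\tilde\Theta)^{-1},\qquad \hat B=2\tr(I-\hat K).
\]
Their population counterparts are
\begin{equation}\label{eq:K}
K=\Big(\sum_{k\ge0}L^{-k}\Theta^\T\diag(S^k\one)\Theta L^{-k}\Big)^{-1},\qquad B=2\tr(I-K).
\end{equation}
The asymptotic variance is
\begin{equation}\label{eq:s}
s^2=8\sum_{k\ge2}\sum_{i,j}(S^k)_{ij}\,(\Theta\Gamma_k\Theta^\T)_{ij}^2,\qquad \Gamma_k=\sum_{j=1}^{k-1}L^{-j}KL^{j-k}.
\end{equation}

\begin{theorem}\label{thm:clt}
Assume (A1)--(A3). Then $cI\preceq K\preceq I$, $B\asymp\sigma^2N\|\Lambda^{-1}\|_\F^2$, $s\asymp\sigma^2\sqrt N\|\Lambda^{-2}\|_\F$, and
\[
\sup_{x\in\RR}\Big|\PP\Big(\frac{\dist^2-\hat B}{s}\le x\Big)-\Phi(x)\Big|\le C\eta^{2/5},
\]
where $\Phi$ is the standard normal distribution function. Moreover, $|\hat B/B-1|\le\eta^{1/2}$ with probability at least $1-C\eta^{2/5}$.
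\end{theorem}

The estimator need not be consistent. At bounded SNR the loss is of order $r$, and every term of \eqref{eq:K} and \eqref{eq:s} contributes.

\begin{remark}\label{rem:iid}
If all variances equal one, summing the series \eqref{eq:K} gives
\[
B=2\sum_{a=1}^r\frac1{\lambda_a^2}\Big(d_1\frac{\lambda_a^2+d_2}{\lambda_a^2+d_1}+d_2\frac{\lambda_a^2+d_1}{\lambda_a^2+d_2}\Big).
\]
This is the first-order loss of the SVD \cite{BGN,Xia}. If also $\lambda_r^2\gg N$, then $s^2=(8+o(1))N\|\Lambda^{-2}\|_\F^2$, which agrees with the variance in \cite{Xia}. In that setting, ignorance of $\Lambda$ and of the noise law thus changes neither the radius nor the scale of the fluctuations, to leading order.
\end{remark}

\section{Normal approximation after studentization}\label{sec:stud}

The variance \eqref{eq:s} depends on the rows $\theta_i$ of $\Theta$ and on the entries of $S$. At bounded SNR neither can be estimated individually. Only weighted averages of the matrices $\theta_i\theta_i^\T$ are needed, however, and these can be estimated after a correction. With $\tilde\theta_i$ the rows of $\tilde\Theta$, written as column vectors, set
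\begin{gather*}
\hat Q_i=\tilde\theta_i\tilde\theta_i^\T-\sum_j\hat S_{ij}\,\tilde L^{-1}\tilde\theta_j\tilde\theta_j^\T\tilde L^{-1},\qquad
\hat\Gamma_k=\sum_{j=1}^{k-1}\tilde L^{-j}\hat K\tilde L^{j-k},\\
\hat s^2=8\sum_{k\ge2}\sum_{i,j}(\hat S^k)_{ij}\tr\big(\hat\Gamma_k\hat Q_i\hat\Gamma_k\hat Q_j\big).
\end{gather*}

\begin{theorem}\label{thm:stud}
Assume (A1)--(A3). Then $|\hat s/s-1|\le\eta^{1/2}$ with probability at least $1-C\eta^{2/5}$, and
\begin{equation}\label{eq:main}
\sup_{x\in\RR}\Big|\PP\Big(\frac{\dist^2[(\hat U,\hat V),(U,V)]-\hat B}{\hat s}\le x\Big)-\Phi(x)\Big|\le C\eta^{2/5}.
\end{equation}
\end{theorem}

The statistics $\hat U,\hat V,\hat B,\hat s$ are functions of $Y$ and $r$ alone. If $b\asymp\sigma$, the theorem applies for $\nu$ up to $N^{1/3}/(\log N)^C$. We have not tried to optimize the logarithmic factors or the exponent $2/5$.

\begin{remark}[Finite moments]
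Replace the moment bound in (A1) by $\EE|Z_{ij}|^p\le\sigma^p/\delta$ for a single $p>4$, and compute $\eta$ with $b=\sigma N^{1/4+1/p}$. Then \eqref{eq:main} holds with the additional term $CN^{1-p/4}$.

To see this, let $a=\EE Z_{ij}\mathbb I(|Z_{ij}|>b)$. Independently of everything else, let $Z'_{ij}=b\,\mathrm{sign}(a)$ with probability $|a|/(b+|a|)$, and $Z'_{ij}=Z_{ij}\mathbb I(|Z_{ij}|\le b)$ otherwise. Then $Z'_{ij}$ is centered, is bounded by $b$, and has variance $(1+o(1))\sigma_{ij}^2$. Also $\PP(Z'\ne Z)\le CN^2(\sigma/b)^p=CN^{1-p/4}$. Now apply Theorem~\ref{thm:stud} to $M+Z'$, with $\sqrt2\sigma$ and $\delta/4$ in place of $\sigma$ and $\delta$.
\end{remark}

\section{Confidence regions of singular subspaces}\label{sec:cr}

Let $z_\alpha=\Phi^{-1}(1-\alpha)$. Among pairs $(U_0,V_0)$ with $r$ orthonormal columns each, define the ball
\[
\mathcal M_\alpha=\big\{(U_0,V_0):\ \dist^2[(\hat U,\hat V),(U_0,V_0)]\le\hat B+z_\alpha\hat s\big\}.
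\]
Since $s\le CB/\sqrt N$, Theorems~\ref{thm:clt} and~\ref{thm:stud} give the following.

\begin{theorem}\label{thm:cr}
Assume (A1)--(A3). For every $\alpha\in(0,1)$,
\[
\big|\PP\big((U,V)\in\mathcal M_\alpha\big)-(1-\alpha)\big|\le C\eta^{2/5}.
\]
With probability at least $1-C\eta^{2/5}$, the squared radius differs from $B$ by at most $C(1+|z_\alpha|)\eta^{1/2}B$.
\end{theorem}

The squared distance is never more than $4r$, and $B\le(1-c)4r$. So the ball is informative in the whole range (A2). The next result shows that $\|\Sigma\|$ cannot be replaced by a smaller multiple of itself, even for Gaussian noise with known variances. Its proof is the standard second moment argument; see \cite{BMVVX}.

\begin{theorem}\label{thm:lower}
Let $Z$ be Gaussian with $\sigma_{ij}^2=f_ig_j\in[\delta\sigma^2,\sigma^2]$, where $f_i,g_j>0$, and let $\lambda^2\le(1-\delta)\|\Sigma\|$. Let $M=\lambda uv^\T$, where $u_i=\pm f_i/\|f\|$ and $v_j=\pm g_j/\|g\|$ with independent uniform signs. As $\min(d_1,d_2)\to\infty$, every estimator satisfies $\dist^2[(\hat u,\hat v),(u,v)]\to4$ in probability. Hence every ball with coverage at least $1-\alpha$ has squared radius at least $4-o(1)$ with probability at least $1-\alpha-o(1)$.
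\end{theorem}

\begin{remark}[Symmetric matrices]\label{rem:sym}
Theorems~\ref{thm:rep}--\ref{thm:cr} also hold for a symmetric $N\times N$ matrix $Y=M+Z$ with independent noise on and above the diagonal. No dilation is used, so $\hat A=Y$, $W=Z$ and $S=\Sigma$. The pair $(\Theta,L)$ consists of the $r$ eigenpairs of $M$ of largest modulus, and $(\bar\Theta,\bar L)$ of all the nonzero ones. In Step~3 one takes the $r$ real zeros of largest modulus, with $\tilde\Theta=(x_1,\dots,x_r)$ and $\tilde L=\diag(\tilde\lambda_a)$. The loss is $\|\tilde\Theta\hat K\tilde\Theta^\T-\Theta\Theta^\T\|_\F^2$. The proofs below cover both models.
\end{remark}

\begin{remark}[Examples]
Let $d_1\asymp d_2$ and let $\nu$ be bounded.

For Bernoulli or Poisson entries with means of order $\rho$ and at most $1/2$, we have $\sigma^2\asymp\rho$ and $b\asymp1$. So (A3) only asks that $N\rho\ge(\log N)^C$, while $\lambda_r$ may be as small as a multiple of $\sqrt{N\rho}$. The data-driven results of \cite{BAC} need $N\rho\gg\sqrt N$ and $\lambda_r\asymp N\rho$. In a sparse block model with two equal communities, (A2) is the Kesten--Stigum condition.

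In matrix completion, let each entry be observed independently with probability $\rho$ and set to zero otherwise. Suppose the errors are sub-exponential with variances of order one, and the signal has bounded entries. Then $b/\sigma\asymp\rho^{-1/2}$, and (A3) again reads $N\rho\ge(\log N)^C$. The value of $\rho$ need not be known.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Conventions}

The procedure is equivariant under rescaling, so we divide $Y$ by $\sigma\sqrt N$. Put $q=\sigma\sqrt N/b\le\sqrt N$ and $\varrho=\max(\|S\|,\delta)\le1$. In the new units,
\[
S_{ij}\le\frac1N,\quad \EE|W_{ij}|^p\le S_{ij}\Big(\frac pq\Big)^{p-2},\quad \frac\eta\nu=\sqrt{\frac\nu N}+\frac1q,\quad \lambda_r^2\ge(1+\delta)\max(\varrho,\lambda_{r+1}^2).
\]
The rows of $S$ have norm at most $N^{-1/2}$. Hence, for $k\ge1$,
\begin{equation}\label{eq:Sk}
(S^k)_{ij}\le C\varrho^k/N,\qquad \sum_{\gamma\text{ of length }k\text{ with a repeated vertex}}S_\gamma\le Ck^2\varrho^k .
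\end{equation}
The second bound follows from the first, because the sum is at most $\sum_{0\le j<j'\le k}\sum_v(S^j\one)_v(S^{j'-j})_{vv}(S^{k-j'}\one)_v$.

We write $x\prec y$ for $x\le C(\log N)^Cy$, with $C$ independent of $C_0$. We choose $C_0$ last, so that each of the finitely many such factors below is at most $\eta^{-1/20}$. Since $\eta\ge N^{-1/2}$, we may assume that $N$ is large. Set
\[
t=\eta^{-1/5},\quad \mu=\|L^{-1}\|_\F^2,\quad s_0=\frac{\|L^{-2}\|_\F}{\sqrt N},\quad \eps=\frac{t\nu}{\sqrt N},\quad \zeta=t\sqrt{\frac{\mu\nu}N},\quad w_0=\frac{\lambda_r}{(1+\delta)^{1/4}} .
\]
Thus $w_0\ge(1+\delta)^{1/4}\max(\sqrt\varrho,\lambda_{r+1})$. The matrix $\bar\Theta$ has at most $\nu$ columns. So $\mu\le C\nu$ and $\mu\le\sqrt\nu\|L^{-2}\|_\F$, which give
\begin{equation}\label{eq:scales}
\frac{t\mu}{\sqrt N}\le C\zeta,\qquad \zeta\le C\eps,\qquad \eps\le t\eta=\eta^{4/5},\qquad \zeta^2=\eps\,\frac{t\mu}{\sqrt N}\le\eta^{3/5}s_0 .
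\end{equation}

\subsection{Counting non-backtracking walks}

A \emph{system} is a tuple $\gamma=(\gamma_1,\dots,\gamma_m)$ of non-backtracking walks. Its weight is $W_\gamma=\prod_aW_{\gamma_a}$, and $\gamma_a^-,\gamma_a^+$ are the endpoints of $\gamma_a$. Its graph is the union of the walks. A loop counts as a cycle and adds two to the degree. The \emph{shape} of a system is its class under relabeling of the vertices.

A shape is \emph{admissible} if every edge is crossed at least twice in total. Otherwise $\EE W_\gamma=0$. For a shape $\pi$, let $c_0(\pi)$ be the number of components of its graph that are trees. If $f$ is a function of the $2m$ endpoints, $\langle f\rangle_\pi$ denotes its mean when the vertices of $\pi$ receive independent uniform labels in $\{1,\dots,N\}$.

\begin{lemma}\label{lem:count}
Let $m\le2\lceil\log N\rceil$, and fix lengths $0\le k_1,\dots,k_m\le k_*$ with sum $\ell$. For every set $\mathcal C$ of admissible shapes and every $f\ge0$,
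\[
\sum_{\gamma\text{ with shape in }\mathcal C}f(\gamma)\,\EE|W_\gamma|\le[C(\ell+m)]^{50m}\varrho^{\ell/2}\max_{\pi\in\mathcal C}N^{c_0(\pi)}\langle f\rangle_\pi .
\]
\end{lemma}

\begin{proof}
Call a vertex a \emph{node} if it is an endpoint of a walk or has degree at least three. Any other vertex lies on exactly two edges, and a walk that enters by one leaves by the other. So the edges split into \emph{chains} joining nodes, and a walk that enters a chain crosses all of it.

Suppose there are $n$ nodes, $h$ chains and $p$ components, and let $g=h-n+p$ be the cycle rank. Counting degrees gives $2h\ge3(n-2m)$. With $h\le n+g$, this yields $n\le2g+6m$ and $h\le3g+6m$. At most $\min(g,m)$ components contain a cycle, so
\[
n-h=p-g\le c_0(\pi)-(g-m)_+ .
\]

Let chain $a$ have length $j_a$ and be crossed $m_a\ge2$ times. Put $x=\sum_a(m_a-2)$ and $y=\sum_aj_a(m_a-2)\ge x$. Then $\sum_aj_a=(\ell-y)/2$, and $\EE|W_\gamma|$ is at most $(\ell/q)^y$ times the product of $S$ over the edges. Sum over the labels inside the chains using \eqref{eq:Sk}, and then over the labels of the nodes. The contribution of one shape is at most
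\[
C^h\varrho^{\ell/2}\big(\ell/(q\sqrt\varrho)\big)^{x}N^{n-h}\langle f\rangle_\pi .
\]

Put $\bar\ell=\ell+m\le C\log^2N$. A shape is determined by the two ends and the length of each chain, the first node of each walk, and the list of the $2h+x$ oriented crossings of chains. Since $n,2h\le\bar\ell$, at most $\bar\ell^{\,5h+m+x}$ shapes have given $(n,h,x)$. By (A3) we have $\bar\ell^2\le q\sqrt\varrho/2$, so the sum over $x$ costs a factor $2$. There are at most $(\bar\ell+1)^2$ pairs $(n,h)$. Finally, because $(C\bar\ell)^{15}\le N/2$,
\[
2(\bar\ell+1)^2\,\bar\ell^{\,m}\sum_{g\ge0}(C\bar\ell^5)^{3g+6m}N^{-(g-m)_+}\le(C\bar\ell)^{50m}.\qedhere
\]
\end{proof}

We use two more facts. First, a non-backtracking walk in a tree is a path, that is, it repeats no vertex. Second, for systems $\gamma,\gamma'$, the covariance of $W_\gamma$ and $W_{\gamma'}$ vanishes unless they share an edge and $(\gamma,\gamma')$ is admissible, and
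\begin{equation}\label{eq:cov}
|\Cov(W_\gamma,W_{\gamma'})|\le2\,\EE|W_\gamma W_{\gamma'}| .
\end{equation}
This follows edge by edge from $\EE|\xi|^j\,\EE|\xi|^{j'}\le\EE|\xi|^{j+j'}$.

\subsection{Bounds on the noise}

\begin{lemma}\label{lem:norms}
With probability at least $1-C/N$, the numbers $\|W\|_{\max}$ and $\|\hat W\|_{\max}$ are at most $\sqrt\varrho/2$, and for all $k\le k_*$ and complex $|w|\ge w_0$,
\[
\|W^{(k)}\|\prec\varrho^{k/2},\qquad \|\hat S-S\|\prec\frac\eta\nu,\qquad \|\Omega_{\hat W}(w)-\Omega_W(w)\|\prec\frac{\nu}{N|w|}.
\]
\end{lemma}

\begin{proof}
Let $m=2\lceil\log N\rceil$. The systems in $\tr(W^{(k)})^m$ are connected, so Lemma~\ref{lem:count} gives $\EE\|W^{(k)}\|^m\le N(C\log^2N)^{50m}\varrho^{km/2}$. Markov's inequality and a union bound give $\|W^{(k)}\|\prec\varrho^{k/2}$.

\emph{A crude count.} Let $\xi$ be a symmetric matrix with independent centered entries and $\EE|\xi_{ij}|^p\le h^p/N$ for $2\le p\le\ell$. Consider tuples of arbitrary walks from a fixed vertex, with fixed lengths adding up to $\ell$. There are at most $(\ell+1)^\ell$ shapes. A shape with $v$ vertices has at least $v-1$ edges and at most $N^{v-1}$ labelings. Hence $\sum_\gamma|\EE\xi_\gamma|\le(h(\ell+1))^\ell$.

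This applies to $W$ with $h=1$ when $\ell\le q$, and to $q(W^{\circ2}-S)$ with $h=8\ell^2$. Use it for the traces of the $m$-th powers, and for $\EE\|e_i^\T W^k\bar\Theta\|^m$ with $k\le\log N$. With probability at least $1-C/N$,
\begin{equation}\label{eq:crude}
\|W\|\le C\log N,\qquad \|W^{\circ2}-S\|\prec1/q,\qquad \|W^k\bar\Theta\|_{2,\infty}\le C(C\log^2N)^k\sqrt{\nu/N}.
\end{equation}
The third bound holds for all $k\ge0$, since for $k>\log N$ it follows from the first. The second gives $\|W\|_{\max}^2\prec1/q$.

\emph{The threshold.} Let $d$ be the smaller dimension of $Y$, so that $d\ge N/\nu\ge N^{2/3}$. By \eqref{eq:crude} and (A3),
\[
2\|Z\|_\F^2\ge\one^\T S\one-N\|W^{\circ2}-S\|\ge\delta d/2 .
\]
As $\sqrt N\|Z\|^2=o(d)$, the $2\lceil\sqrt N\rceil$-th singular value of $Z$ is at least $c$. The rank of $M$ is less than $\sqrt N$. Weyl's inequalities now give $c\log^3N\le\tau\le C\log^4N$.

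\emph{The residual.} Let $(\check\Theta,\check L)$ be the eigenpairs removed in Step~1, and let $\check P=\check\Theta\check\Theta^\T$. Then
\[
\check\Theta=\bar\Theta D+W\check\Theta\check L^{-1},\qquad D=\bar L\bar\Theta^\T\check\Theta\check L^{-1},
\]
and the first equation shows $\|D\|\le2$. Iterating gives $\check\Theta=\sum_{k\ge0}W^k\bar\Theta D\check L^{-k}$. By \eqref{eq:crude} and the lower bound on $\tau$, we get $\|W^j\check\Theta\|_{2,\infty}\prec\sqrt{\nu/N}$ for $j=0,1,2$.

Put $\Upsilon=\hat W-W=A(I-\check P)-W\check P$. We have $\|A(I-\check P)\|\le\tau+\|W\|\prec1$ and $A=\bar\Theta\bar\Theta^\T A$. Therefore $\|\Upsilon\|_{2,\infty}\prec\sqrt{\nu/N}$. Since $\Upsilon$ is symmetric, $(I-\check P)A=\Upsilon+\check PW$, and this matrix obeys the same row bound. From the factorization
\[
\Upsilon=\bar\Theta\,[(I-\check P)A\bar\Theta]^\T-(W\check\Theta)\check\Theta^\T
\]
we conclude that $\|\Upsilon\|_{\max}+\|W\Upsilon\|_{\max}\prec\nu/N$. In particular $\|\hat W\|_{\max}$ is small.

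The norm of a real or complex symmetric matrix is at most its largest absolute row sum. So
\[
\|\hat S-W^{\circ2}\|\le\max_i\sum_j\big(2|W_{ij}\Upsilon_{ij}|+\Upsilon_{ij}^2\big)\prec\sqrt{\nu/N},
\]
which proves the bound on $\hat S-S$. The part of $\Omega_{\hat W}-\Omega_W$ that is quadratic in the entries is diagonal. Its entries are $w^{-1}[2(W\Upsilon)_{ii}+\|e_i^\T\Upsilon\|^2]$, of modulus $\prec\nu/(N|w|)$. The rest involves the functions $x^4/(w(w^2-x^2))$ and $x^3/(w^2-x^2)$, whose derivatives are at most $Cx^2/|w|^2$ in modulus for $|x|\le\sqrt\varrho/2$. Its absolute row sums are thus at most $C|w|^{-2}\|\Upsilon\|_{\max}\sum_j(W_{ij}^2+\Upsilon_{ij}^2)\prec\nu/(N|w|)$.
\end{proof}

For $g\in\RR^N$ define
\[
\mathcal U_{kl}(g)=\Theta^\T W^{(k)}\diag(g)W^{(l)}\Theta-\mathbb I(k=l)\,\Theta^\T\diag(S^kg)\Theta .
\]

\begin{lemma}\label{lem:second}
With probability at least $1-Ct^{-2}$, the following hold for all $0\le k,l\le k_*$ and all $\Theta_1,\Theta_2\in\{\bar\Theta,\Theta L^{-1}\}$:
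\begin{gather}
\|\Theta_1^\T W^{(k)}\Theta_2\|_\F\prec t\varrho^{k/2}\|\Theta_1\|_\F\|\Theta_2\|_\F/\sqrt N\qquad(k\ge1),\label{eq:iso}\\
\|\mathcal U_{kl}(\one)\|_\F^2+N\sum_i\|\mathcal U_{kl}(Se_i)\|_\F^2\prec\varrho^{k+l}\eps^2,\label{eq:two}\\
\sum_i\|e_i^\T W^{(k)}\Theta\|^4\prec\varrho^{2k}\eps^2.\label{eq:four}
\end{gather}
\end{lemma}

\begin{proof}
We bound expectations with Lemma~\ref{lem:count}. Markov's inequality and a union bound over $k,l$ then give the claims.

For \eqref{eq:iso}, let $a_1(v),a_2(v)$ be the row norms of $\Theta_1,\Theta_2$. The expected square is bounded by a sum over admissible pairs of walks, with $f=a_1(\gamma_1^-)a_1(\gamma_2^-)a_2(\gamma_1^+)a_2(\gamma_2^+)$. If there is a tree component, both walks trace the same path, whose ends are distinct. Then $c_0=1$, and Cauchy--Schwarz gives $\langle f\rangle_\pi\le\|\Theta_1\|_\F^2\|\Theta_2\|_\F^2/N^2$. If $c_0=0$, use $\langle f\rangle_\pi\le N^{-1}\|\Theta_1\|_\F^2\max_va_2(v)^2$. In both cases $N^{c_0}\langle f\rangle_\pi\le\|\Theta_1\|_\F^2\|\Theta_2\|_\F^2/N$.

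For \eqref{eq:two}, let $\|g\|_\infty\le1$. The first term of $\mathcal U_{kl}(g)$ is the sum of $g_iW_{\gamma_1}W_{\gamma_2}\theta_{\gamma_1^+}\theta_{\gamma_2^+}^\T$ over pairs of walks with a common start $i$. By \eqref{eq:cov}, its total variance is bounded by a sum over connected admissible systems of four walks with $f=2(\nu/N)^2$. So this variance is $\prec\varrho^{k+l}\nu^2/N$.

In the mean, shapes with a cycle contribute $\prec\varrho^{(k+l)/2}\nu/N$ in Frobenius norm. A tree shape forces $k=l$ and $\gamma_1=\gamma_2$, a path. By \eqref{eq:Sk}, these shapes contribute $\Theta^\T\diag(S^kg)\Theta$ up to an error $Ck^2\varrho^k\nu/N$. Hence $\EE\|\mathcal U_{kl}(g)\|_\F^2\prec\varrho^{k+l}\nu^2/N$. Apply this to $g=\one$ and to $g=NSe_i$.

The expectation in \eqref{eq:four} is bounded by a sum over connected admissible systems of four walks with $f=(\nu/N)^2$. It is therefore $\prec\varrho^{2k}\nu^2/N$.
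\end{proof}

Let $\mathcal E$ be the event on which both lemmas hold. Then $\PP(\mathcal E^c)\le C\eta^{2/5}$. All bounds with $\prec$ below hold on $\mathcal E$.

\subsection{Proof of Theorem~\ref{thm:rep}}

\paragraph{Inverting the noise part.}
Put $D_0=I$, $D_j=W^{\circ j}$ for odd $j$, and $D_j=\diag(W^{\circ j}\one)$ for even $j\ge2$. Then $wI-W+\Omega_W(w)=\sum_{j\ge0}(-1)^jw^{1-j}D_j$. Also $\|D_j\|\prec\varrho^{j/2}$ uniformly in $j$, because $\|D_j\|\le\|W\|_{\max}^{j-2}\|W\|^2$ for $j\ge2$. We use the Ihara--Bass identity in the form
\begin{equation}\label{eq:IB}
\sum_{j=0}^n(-1)^jW^{(n-j)}D_j=0\qquad(n\ge1).
\end{equation}
To check it, let $N_j$ be the matrix of total weights of the following walks: a non-backtracking walk of length $n-j+1$, followed by $j-1$ more crossings of its last edge. Thus $N_1=W^{(n)}$, and we set $N_{n+1}=0$. For $1\le j\le n$, the product $W^{(n-j)}D_j$ appends $j$ crossings of one edge to a non-backtracking walk. That edge either differs from the last edge of the walk or equals it. So $W^{(n-j)}D_j=N_j+N_{j+1}$, and \eqref{eq:IB} telescopes.

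Let $G_*(w)=\sum_{k=0}^{k_*}w^{-k-1}W^{(k)}$ for $|w|\ge w_0$. Then $\|G_*\|\prec1/|w|$. By \eqref{eq:IB} and the choice of $k_*$,
\[
\|G_*(wI-W+\Omega_W)-I\|\prec\sum_{n>k_*}(\sqrt\varrho/|w|)^n\le C/(N|w|^2).
\]
Now $H+A=wI-W+\Omega_{\hat W}$. By Lemma~\ref{lem:norms}, $G=(H+A)^{-1}$ exists for all $|w|\ge w_0$, and
\begin{equation}\label{eq:G}
\|G-G_*\|\prec\nu/(N|w|^3).
\end{equation}

\paragraph{Reduction to the signal space.}
Let $F=\bar\Theta^\T G\bar\Theta$ and $\Xi=w^2F-wI$. By \eqref{eq:G},
\begin{equation}\label{eq:Xi}
\Xi=\sum_{k=1}^{k_*}w^{1-k}\bar\Theta^\T W^{(k)}\bar\Theta+\Xi_0,\qquad\|\Xi_0\|\prec\frac{\nu}{N|w|}.
\end{equation}
So $\|\Xi\|_\F\prec\eps$ by \eqref{eq:iso}. Hence $F$ is invertible, and
\[
F^{-1}=wI-E,\qquad E=\Xi-\Xi(wI+\Xi)^{-1}\Xi,\qquad\|E\|_\F\prec\eps .
\]
The matrix $E(w)$ is symmetric, analytic in $w$, and real for real $w$. Put $T=F^{-1}-\bar L=wI-\bar L-E$. From $H=G^{-1}-\bar\Theta\bar L\bar\Theta^\T$ we get
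\begin{equation}\label{eq:HT}
H\,G\bar\Theta F^{-1}=\bar\Theta\,T .
\end{equation}
Every null vector of $H$ lies in the range of $G\bar\Theta$. So $y\mapsto x=G\bar\Theta F^{-1}y$ maps $\ker T$ bijectively onto $\ker H$. Since $F'=-\bar\Theta^\T GH'G\bar\Theta$, this map satisfies $x^\T H'x=y^\T T'y$.

\paragraph{Location of the zeros.}
Let $w_1=(w_0+\lambda_r)/2$. Cauchy's estimate gives $\|E'\|\le1/2$ on $|w|\ge w_1$. Suppose that $T(w)y=0$ with $|w|\ge w_0$ and $\|y\|=1$. Then $w$ is within $\|E\|$ of an eigenvalue of $\bar L$. By the choice of $w_0$, this is an eigenvalue of $L$. So the segment from $\operatorname{Re}w$ to $w$ lies in the region $|w|\ge w_1$, and
\[
|\operatorname{Im}w|=|\operatorname{Im}\,y^*(E(w)-E(\operatorname{Re}w))y|\le|\operatorname{Im}w|/2 .
\]
Thus $w$ is real.

On the real half-lines $|w|\ge w_1$ we have $T'\succeq I/2$. The number of negative eigenvalues of $T(w_1)$ equals the number of positive eigenvalues of $L$. This is therefore the total dimension of the kernels of $T(w)$ over $w\ge w_1$. The negative half-line is treated in the same way.

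At each zero, $H'$ is positive definite on $\ker H$. Take the Schur complement with respect to $\ker H$ and its orthogonal complement. It shows that $\det H$ vanishes to order $\dim\ker H$, and that $H^{-1}$ has a simple pole with residue $\sum x_ax_a^\T$, for vectors normalized as in \eqref{eq:norm}. So Step~3 is well defined. In the rectangular model, $H(-w)=-JH(w)J$ with $J=\diag(I_{d_1},-I_{d_2})$, and the negative zeros are $-\tilde\lambda_a$ with null vectors $Jx_a$.

At infinity $H^{-1}=I/w+O(|w|^{-2})$. The residue theorem gives, in both models,
\begin{equation}\label{eq:contour}
\tilde\Theta\tilde\Theta^\T=I-\frac1{2\pi i}\oint H^{-1}dw,\qquad
\tilde\Theta\tilde L^{-1}\tilde\Theta^\T=-\frac1{2\pi i}\oint H^{-1}\frac{dw}{w},
\end{equation}
where the contour is the circle $|w|=w_0$.

\paragraph{Evaluation of the integrals.}
Let $\iota=\bar\Theta^\T\Theta$, so that $\bar\Theta\iota=\Theta$ and $\bar L\iota=\iota L$. Put $R=\iota(wI-L)^{-1}$. On the circle,
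\[
\|L(wI-L)^{-1}\|\le C,\qquad\|T^{-1}\|\le C/\lambda_r,\qquad\|F^{-1}T^{-1}\|\le C .
\]
Hence $\|R\|_\F^2\le C\mu$, and \eqref{eq:iso} and \eqref{eq:Xi} give $\|\Xi R\|_\F+\|ER\|_\F\prec\zeta$. From \eqref{eq:HT} and $T^{-1}\iota=R+T^{-1}ER$,
\begin{align}
\Theta^\T H^{-1}\Theta&=(wI-L)^{-1}+R^\T ER+R^\T ET^{-1}ER,\label{eq:e1}\\
H^{-1}\Theta&=G\bar\Theta\,[\,wR+(F^{-1}T^{-1}-I)ER\,].\label{eq:e2}
\end{align}

Let $\Delta=\Theta^\T\tilde\Theta\tilde\Theta^\T\Theta-I$. The three matrices $R^\T ET^{-1}ER$, $R^\T\Xi(wI+\Xi)^{-1}\Xi R$ and $R^\T\Xi_0R$ have nuclear norm $\prec\zeta^2/\lambda_r$. The other terms in \eqref{eq:e1} are integrated using $(wI-L)^{-1}=-\sum_{j\ge1}w^{j-1}L^{-j}$. We obtain
\begin{equation}\label{eq:Delta}
\|\Delta-\Delta_1\|_*\prec\zeta^2,\qquad\Delta_1=-\sum_{k=2}^{k_*}\sum_{j=1}^{k-1}L^{-j}\Theta^\T W^{(k)}\Theta L^{j-k}.
\end{equation}
This proves \eqref{eq:rep2}. Next apply \eqref{eq:iso} with $\Theta_1=\Theta_2=\Theta L^{-1}$, together with \eqref{eq:scales}, to get
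\begin{equation}\label{eq:DeltaF}
\|\Delta\|_\F\prec t\mu/\sqrt N\le C\zeta .
\end{equation}
In particular $I+\Delta$ is invertible, so $\tilde\Theta$ has full column rank.

Write the polar decomposition $\Theta^\T\tilde\Theta=(I+\Delta)^{1/2}O$, and put
\[
X=\tilde\Theta O^\T=\tilde\Theta\tilde\Theta^\T\Theta(I+\Delta)^{-1/2},\qquad\Psi=\sum_{k=0}^{k_*}W^{(k)}\Theta L^{-k}.
\]
By \eqref{eq:G} and \eqref{eq:e2}, $\|H^{-1}\Theta-wG_*\Theta(wI-L)^{-1}\|_\F\prec\zeta/\lambda_r$. Integration gives $\|\tilde\Theta\tilde\Theta^\T\Theta-\Psi\|_\F\prec\zeta$. Since $\|\Psi\|\prec1$, it follows from \eqref{eq:DeltaF} that
\begin{equation}\label{eq:X}
\|X-\Psi\|_\F\prec\zeta .
\end{equation}
This proves \eqref{eq:rep1}. \qed

\subsection{Proof of Theorem~\ref{thm:clt}}

The quantities $\dist^2$, $\hat B$ and $\hat s$ do not change when $(\tilde\Theta,\tilde L)$ is replaced by $(X,O\tilde LO^\T)$. We make this replacement from now on. Then $\hat K=(X^\T X)^{-1}$ and $\Theta^\T X=(I+\Delta)^{1/2}$.

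\paragraph{Orders of magnitude.}
By \eqref{eq:Sk}, $I\preceq K^{-1}\preceq CI$ and $\tr(K^{-1}-I)\le C\mu$. Put $\Pi_k=\Theta\Gamma_k\Theta^\T$ and $\beta_k=k\lambda_r^{2-k}\|L^{-2}\|_\F$. Since $0\preceq L^{-1}KL^{-1}\preceq L^{-2}$,
\begin{equation}\label{eq:beta}
\|\Pi_k\|_\F=\|\Gamma_k\|_\F\le\beta_k,\qquad\|\Pi_k\|_{\max}\le\frac{\beta_k\nu}N,\qquad\sum_{k\ge2}k^{200}\varrho^{k/2}\beta_k\le C\sqrt N s_0 .
\end{equation}
Hence $B\le C\mu$ and $s\le Cs_0$.

For the lower bounds, let $\mathcal I$ be the smaller of the two blocks of indices, or all indices in the symmetric model. For $i,j\in\mathcal I$ we have $(S\one)_i\ge c$ and $(S^2)_{ij}\ge c/N$. The term $k=1$ in \eqref{eq:K} gives $B\ge c\tr(K^{-1}-I)\ge c\mu$. Since $\Pi_2\succeq c\,\Theta L^{-2}\Theta^\T$, the $\mathcal I\times\mathcal I$ block of $\Pi_2$ has Frobenius norm at least $c\|L^{-2}\|_\F$. So the term $k=2$ in \eqref{eq:s} gives $s\ge cs_0$. In the original units these are the stated orders.

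\paragraph{The Gram matrix.}
Put $Q_i=\theta_i\theta_i^\T$ and $\bar Q_i=\sum_{k\ge0}\sum_j(S^k)_{ij}L^{-k}Q_jL^{-k}$, so that $\sum_i\bar Q_i=K^{-1}$. For $g\in\RR^N$,
\begin{equation}\label{eq:gram}
\Psi^\T\diag(g)\Psi=\sum_ig_i\bar Q_i+\sum_{k,l\le k_*}L^{-k}\mathcal U_{kl}(g)L^{-l}+\mathcal R(g).
\end{equation}
Here $\mathcal R(g)$ comes from the terms $k>k_*$ of $\bar Q_i$, and $\|\mathcal R(g)\|_*\le C\|g\|_\infty\mu/N$. Take $g=\one$ and use \eqref{eq:two} and \eqref{eq:X}. This gives $\|X^\T X-K^{-1}\|_\F\prec\eps$, and so
\begin{equation}\label{eq:Khat}
\|\hat K-K\|_\F\prec\eps .
\end{equation}

For $\hat B$ we need a bound proportional to $\mu$. Let $\Psi_1=\Psi-\Theta$ and $X_\perp=(I-\Theta\Theta^\T)X$. The terms with $k,l\ge1$ in \eqref{eq:gram} give $\|\Psi_1^\T\Psi_1-(K^{-1}-I)\|_*\prec\mu\eps$. We have $\|\Psi_1\|_\F\prec\sqrt\mu$, and $\|\Theta^\T\Psi_1\|_\F\prec\zeta$ by \eqref{eq:iso}. Thus $\|X_\perp-\Psi_1\|_\F\prec\zeta$. Also $\|\Delta\|_*\le\sqrt\nu\|\Delta\|_\F\prec\mu\eps$. As $X^\T X=I+\Delta+X_\perp^\T X_\perp$, we get $\|X^\T X-K^{-1}\|_*\prec\mu\eps$. Therefore $|\hat B-B|\prec\eps B$, which is the last claim of the theorem.

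\paragraph{Linearization.}
The projector on the estimated subspace is $X\hat KX^\T$. Its inner product with $\Theta\Theta^\T$ is $\tr(\hat K(I+\Delta))$. This gives the exact identity
\[
\dist^2-\hat B=-2\tr(\hat K\Delta).
\]
Let $\mathcal T=-\tr(K\Delta_1)=\sum_{k=2}^{k_*}\langle\Pi_k,W^{(k)}\rangle$. By \eqref{eq:Delta}, \eqref{eq:DeltaF}, \eqref{eq:Khat} and \eqref{eq:scales},
\begin{equation}\label{eq:lin}
|\dist^2-\hat B-2\mathcal T|\le2\|\hat K-K\|_\F\|\Delta\|_\F+2\|\Delta-\Delta_1\|_*\prec\zeta^2\le\eta^{3/5}s_0 .
\end{equation}

\paragraph{Normal approximation of $\mathcal T$.}
Write $\mathcal T=\sum_\gamma a_\gamma W_\gamma$, where $a_\gamma=(\Pi_k)_{\gamma^-\gamma^+}$ for a non-backtracking walk of length $k$. Let $\mathcal T_0$ be the part of the sum over paths. Two walks that are not paths form no tree component. So Lemma~\ref{lem:count} and \eqref{eq:beta} give
\begin{equation}\label{eq:T0}
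\EE(\mathcal T-\mathcal T_0)^2\le Cs_0^2\nu^2/N\le Cs_0^2\eta^2 .
\end{equation}
The weights of two paths are orthogonal unless the paths agree up to reversal. Hence $v^2:=\EE\mathcal T_0^2=2\sum_{\text{paths}}a_\gamma^2S_\gamma$. By \eqref{eq:Sk}, \eqref{eq:beta} and the choice of $k_*$,
\begin{equation}\label{eq:v}
|4v^2-s^2|\le Cs_0^2\nu^2/N .
\end{equation}

Fix an order on the edges. Let $\xi_e$ be the sum of $a_\gamma W_\gamma$ over the paths whose largest edge is $e$. These are martingale differences with sum $\mathcal T_0$. For martingale differences with finite fourth moments and total variance $v^2$, the theorem of Heyde and Brown \cite{HB} states that
\[
\sup_x\Big|\PP\Big(\sum_e\xi_e\le vx\Big)-\Phi(x)\Big|\le C\,v^{-4/5}\Big(\sum_e\EE\xi_e^4+\Var\sum_e\xi_e^2\Big)^{1/5}.
\]
In $\sum_e\EE\xi_e^4$ all four paths share an edge. In $\Var\sum_e\xi_e^2$ there are two pairs of paths, each pair shares an edge, and the two pairs must share an edge. By \eqref{eq:cov}, both terms are at most $2\sum|a_{\gamma_1}\cdots a_{\gamma_4}|\,\EE|W_\gamma|$, summed over connected admissible systems of four paths.

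Bound two of the four coefficients by the maximum norm. Apply Cauchy--Schwarz to the other two, noting that a path has distinct ends. Since $c_0\le1$, for lengths $k_1,\dots,k_4$ we get
\[
N^{c_0}\langle f\rangle_\pi\le N\cdot(\nu/N)^2\cdot N^{-2}\,\beta_{k_1}\beta_{k_2}\beta_{k_3}\beta_{k_4}.
\]
By Lemma~\ref{lem:count} and \eqref{eq:beta}, the sum over all lengths is at most $Cs_0^4\nu^2/N\le Cs_0^4\eta^2$. So $\mathcal T_0/v$ is within $C\eta^{2/5}$ of $\mathcal N(0,1)$ in Kolmogorov distance.

By \eqref{eq:lin}, \eqref{eq:T0} and Chebyshev's inequality, $|\dist^2-\hat B-2\mathcal T_0|\le C\eta^{1/2}s$ outside an event of probability $C\eta^{2/5}$. Together with \eqref{eq:v} and the boundedness of $\Phi'(x)$ and $x\Phi'(x)$, this proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:stud}}

By \eqref{eq:e1}, $\|\Theta^\T H^{-1}\Theta-(wI-L)^{-1}\|_\F\prec\zeta/\lambda_r$ on the circle. The second formula in \eqref{eq:contour} then gives $\|(I+\Delta)^{1/2}\tilde L^{-1}(I+\Delta)^{1/2}-L^{-1}\|_\F\prec\zeta/\lambda_r$. With \eqref{eq:DeltaF}, \eqref{eq:Khat} and $\|\tilde L^{-1}\|\le1/w_0$, we obtain for all $k\ge2$
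\begin{equation}\label{eq:Gam}
\|\tilde L^{-1}-L^{-1}\|_\F\prec\eps/\lambda_r,\qquad\|\hat\Gamma_k-\Gamma_k\|_\F\prec\eps\,k^2w_0^{2-k}\|L^{-2}\|_\F .
\end{equation}

For a family $P=(P_i)_{i\le N}$ of matrices and an $N\times N$ matrix $D$, write $(DP)_i=\sum_jD_{ij}P_j$. Define $|P|_\F^2=\sum_i\|P_i\|_\F^2$ and $|P|^2=\sum_i\|P_i\|^2$. Then $|P|\le|P|_\F$ and $|DP|_\F\le\|D\|\,|P|_\F$. The matrices $Q_i$ and $\bar Q_i$ are positive semidefinite with bounded sums, and the entries of $S$ and $S^2$ are at most $1/N$. So
\begin{equation}\label{eq:SQ}
|SQ|+|S^2\bar Q|\le C/\sqrt N,\qquad|S\bar Q|_\F\le C\sqrt{\nu/N}.
\end{equation}

Now take $P_i=\tilde\theta_i\tilde\theta_i^\T$. By \eqref{eq:four}, Minkowski's inequality and \eqref{eq:X},
\[
|P|_\F^2\le8\sum_i\|e_i^\T\Psi\|^4+8\|X-\Psi\|_\F^4\prec\eps^2 .
\]
Hence $|(\hat S-S)P|_\F\prec\eps\eta/\nu=t\eta/\sqrt N$. Next, $(SP)_i=X^\T\diag(Se_i)X$ and $\|Se_i\|_\infty\le1/N$. So \eqref{eq:gram}, \eqref{eq:two} and \eqref{eq:X} give $|SP-S\bar Q|_\F\prec\eps/\sqrt N$. Using \eqref{eq:SQ} and $\|\hat S-S\|\prec\eta/\nu$ once more,
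\[
|\hat SP-S\bar Q|_\F+|\hat S^2P-S^2\bar Q|_\F\prec t\eta/\sqrt N .
\]
By the definitions, $\hat S\hat Q=\hat SP-\tilde L^{-1}(\hat S^2P)\tilde L^{-1}$ and $SQ=S\bar Q-L^{-1}(S^2\bar Q)L^{-1}$. With \eqref{eq:Gam} and \eqref{eq:SQ}, this gives
\begin{equation}\label{eq:Qhat}
|\hat S\hat Q-SQ|\prec t\eta/\sqrt N .
\end{equation}

Consider the multilinear form $\mathcal V(D,\Gamma,\Gamma',P,P')=\sum_{i,j}D_{ij}\tr(\Gamma P_i\Gamma'P'_j)$. By Cauchy--Schwarz,
\[
|\mathcal V(D,\Gamma,\Gamma',P,P')|\le\|D\|\,\|\Gamma\|_\F\|\Gamma'\|_\F\,|P|\,|P'| .
\]
The $k$-th term of $s^2$ is $8\mathcal V(S^{k-2},\Gamma_k,\Gamma_k,SQ,SQ)$, and that of $\hat s^2$ is the same expression with hats. Put $\varrho'=(1+\delta)^{1/4}\varrho$. Then $\|\hat S\|\le\varrho'$ and $\|\hat S^{k-2}-S^{k-2}\|\prec\eta k\varrho'^{\,k-2}$, while $\varrho'/w_0^2\le(1+\delta)^{-1/4}$. Change the five arguments one at a time, using \eqref{eq:beta} and \eqref{eq:Gam}--\eqref{eq:Qhat}. The series for $\hat s^2$ converges, and
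\[
|\hat s^2-s^2|\prec t\eta\,s_0^2\sum_{k\ge2}k^5(\varrho'/w_0^2)^{k-2}\le C\eta^{4/5}s^2 .
\]
So $|\hat s/s-1|\le\eta^{1/2}$ on $\mathcal E$. Since $x\Phi'(x)$ is bounded, \eqref{eq:main} follows from Theorem~\ref{thm:clt}. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $\mathcal L_M$ be the likelihood ratio of $M+Z$ with respect to $Z$, and let $\mathcal L$ be its average over the signs. Given $Y$, draw $(u',v')$ from the posterior, and put $\phi=\langle u,u'\rangle^2+\langle v,v'\rangle^2\le2$. Write $\EE_0$ for expectation under pure noise and $\EE_\otimes$ for expectation over two independent draws from the prior. Splitting according to whether $\mathcal L\le x$, we have for every $x>0$
\[
\EE\phi=\EE_0\big[\mathcal L^{-1}\EE_\otimes(\phi\,\mathcal L_M\mathcal L_{M'})\big]\le2x+x^{-1}\EE_\otimes\big(\phi\,\EE_0\mathcal L_M\mathcal L_{M'}\big).
\]
Since $\|\Sigma\|=\|f\|\|g\|$,
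\[
\EE_0\mathcal L_M\mathcal L_{M'}=\exp\Big(\sum_{i,j}M_{ij}M'_{ij}/\sigma_{ij}^2\Big)=e^{\kappa\xi\xi'},\qquad\kappa=\lambda^2/\|\Sigma\|\le1-\delta .
\]
Here $\xi,\xi'$ are independent Rademacher sums of unit variance. For $0\le\kappa'<1$ they satisfy $\EE_\otimes e^{\kappa'\xi\xi'}\le\EE_\otimes e^{\kappa'^2\xi^2/2}\le(1-\kappa'^2)^{-1/2}$. Also $\EE_\otimes\phi\le\delta^{-2}(d_1^{-1}+d_2^{-1})\to0$. H\"older's inequality gives $\EE_\otimes(\phi e^{\kappa\xi\xi'})\to0$, and hence $\EE\phi\to0$.

For any estimator,
\[
\EE\langle\hat u,u\rangle^2\le\EE\big\|\EE(uu^\T\mid Y)\big\|_\F\le(\EE\langle u,u'\rangle^2)^{1/2}\to0,
\]
and likewise for $v$. The squared distance equals $4-2\langle\hat u,u\rangle^2-2\langle\hat v,v\rangle^2$, so it tends to $4$ in probability. Applying this to the center of a ball gives the last claim. \qed

\end{document}
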